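\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\g{\mathfrak{g}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cN{\mathcal{N}}
\def\cU{\mathcal{U}}
\def\cZ{\mathcal{Z}}
\def\Chatz{\widehat{\mathcal{C}}_{\mathbb{Z}}}
\def\Hom{\operatorname{Hom}}
\def\rank{\operatorname{rank}}
\def\diag{\operatorname{diag}}
\def\tr{\operatorname{tr}}
\numberwithin{equation}{section}

\title{Homology concordance and the fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

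\begin{document}

\begin{abstract}
We compare concordance and homology concordance for knots in integer homology three-spheres. We construct a knot in the boundary of a smooth contractible four-manifold which is smoothly slice in a homology ball, but which bounds neither a locally flat nor a piecewise linear disk in any contractible four-manifold. More generally, for each perfect sofic group with a balanced presentation, we construct a homology slice knot which forces that group to be a subquotient of the fundamental group of every homology cobordism carrying a concordance from it. We also show that no algorithm decides whether a knot in a homology sphere bounds a null-homologous disk in a simply connected positive definite four-manifold. The obstruction is an extension theorem for unitary representations over closed topological four-manifolds, proved by a finite-dimensional count of flat connections.
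\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Zeeman \cite{Zeeman} conjectured that a knot in the boundary of a contractible four-manifold need not bound a piecewise linear (PL) disk in that manifold. This was confirmed by Akbulut \cite{Akbulut}, and Levine \cite{Levine} later found a knot in such a boundary which bounds no PL disk in any homology ball. Subsequent work has been organized around the group $\Chatz$ of knots in boundaries of smooth homology balls, taken up to concordance in smooth homology cobordisms. The quotient of $\Chatz$ by the subgroup $\mathcal{C}_\Z$ of knots in $S^3$ is now known to be very large, through work of Hom--Levine--Lidman \cite{HLL}, Zhou \cite{Zhou}, and Dai--Hom--Stoffregen--Truong \cite{DHST}.

In this paper, we ask what is lost when contractible manifolds are replaced by homology balls. For knots in $S^3$, this is the open question, recalled in \cite{DHST}, of whether concordance agrees with homology concordance. For knots in other homology spheres, it includes the question of whether the class of a knot in $\Chatz/\mathcal{C}_\Z$ decides the existence of a PL disk in some contractible filling. Invariants of homology concordance, including the local equivalence class of the knot Floer complex, cannot address either question.

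We show that for knots in homology spheres the two theories differ. In fact, a knot which is trivial in $\Chatz$ can prescribe a large part of the fundamental group of any four-manifold in which it is concordant to another knot. Recall that a finite presentation is \emph{balanced} if it has as many relators as generators, and that residually finite groups and amenable groups are sofic.

\begin{theorem}\label{thm:main}
Let $P$ be a perfect sofic group with a balanced presentation. Then there are a knot $K$ in a homology sphere $Y$ and a surjection $q\colon \pi_1(Y)\to P$ such that:
\begin{enumerate}
\item $Y$ bounds a smooth contractible four-manifold.
\item $K$ bounds a smooth disk in a smooth homology ball with fundamental group $P$.
\item If $W'$ is a topological homology cobordism containing a locally flat concordance from $(Y,K)$ to any knot in any homology sphere, then $q$ factors through the image of $\pi_1(Y)\to\pi_1(W')$.
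\end{enumerate}
\end{theorem}

\noindent
For example, $P$ may be the fundamental group of any homology three-sphere. Part (2) shows that the constraint in (3) is attained. Taking $P\neq 1$ gives:

\begin{corollary}\label{cor:zeeman}
There is a knot in the boundary of a smooth contractible four-manifold which is trivial in $\Chatz$, but which bounds no locally flat disk in any contractible topological four-manifold and no PL disk in any contractible PL four-manifold.
\end{corollary}

The closest precedent is in the smooth theory of homology cobordism. Taubes \cite{Taubes} showed that $\Sigma(2,3,5)\#-\Sigma(2,3,5)$, which bounds a homology ball, bounds no smooth contractible manifold, and Daemi \cite{Daemi} produced nontrivial $SU(2)$-representations on many smooth homology cobordisms. These results fail topologically, since every homology sphere bounds a contractible topological manifold \cite{FQ}. In Theorem~\ref{thm:main} the three-manifold is unobstructed in both categories, and the constraint comes from the knot.

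Our obstruction is a four-dimensional form of a theorem of Gerstenhaber and Rothaus \cite{GR}. Their theorem implies that unitary representations extend over homology cobordisms without three-handles, which is how it enters the study of ribbon concordance \cite{Gordon, DLVW}. The following statement makes no assumption on handles. Here $H_2(V;\rho)$ denotes homology with coefficients in the adjoint representation of $\rho$.

\begin{theorem}\label{thm:extension}
Let $X$ be a closed, connected, oriented topological four-manifold. Let $V\subset X$ be a compact, connected, codimension-zero submanifold with the homotopy type of a finite two-complex, such that $H_1(V;\Z)\to H_1(X;\Z)$ is an isomorphism and $b_2(V)=b^+(X)$. Let
\[
\rho_s\colon \pi_1(V)\to U(N), \qquad s\in[0,1],
\]
be a continuous path of representations with $\rho_0$ trivial. If the intersection form on $H_2(V;\rho_s)$ is positive definite for every $s$, then $\rho_1$ extends to $\pi_1(X)$.
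\end{theorem}

The proof imitates the anti-self-duality equation on a finite cell complex. The device of discarding a definite half of an obstruction space is due to Borisov and Joyce \cite{BJ}, and the isotropy statement which justifies it is analogous to one of Oh and Thomas \cite{OT}; both papers concern sheaves on Calabi--Yau fourfolds. A related identity for the square of the curvature is used in \cite{Disk} to obstruct disk embedding. Our proofs do not depend on these works.

\subsection{Topological applications}

The behavior in Theorem~\ref{thm:main} occurs in every homology concordance class.

\begin{proposition}\label{prop:everyclass}
Let $P$ be as in Theorem~\ref{thm:main}. Every class in $\Chatz$ has a representative such that $P$ is a subquotient of $\pi_1(W')$ for every topological homology cobordism $W'$ carrying a locally flat concordance from that representative.
\end{proposition}

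Our construction also applies to unbalanced presentations, with homology balls replaced by definite manifolds. Following Cochran, Harvey, and Horn \cite{CHH}, who consider knots in $S^3$, we call $K\subset Y$ \emph{$0$-positive} if it bounds a null-homologous disk in a simply connected, positive definite four-manifold with boundary $Y$. This notion has a smooth and a topological version.

\begin{theorem}\label{thm:undecidable}
No algorithm decides whether a knot in a homology sphere is smoothly $0$-positive, and no algorithm decides whether it is topologically $0$-positive. There is an integer $b$ such that both statements remain true if the four-manifold is required to have second Betti number $b$.
\end{theorem}

\begin{remark}
We do not settle whether concordance and homology concordance agree for knots in $S^3$, since our argument needs $\pi_1(Y)$ to be nontrivial. Nor do we prove Theorem~\ref{thm:undecidable} with $b=0$. Triviality of balanced presentations was recently shown to be undecidable \cite{TwoRelator}. The case $b=0$ would follow from Theorem~\ref{thm:general} below if the nontrivial groups in such a family could be chosen to have nontrivial sofic quotients.
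\end{remark}

\subsection*{Organization}
In Section~\ref{sec:background}, we collect the facts we need about twisted intersection forms. Section~\ref{sec:overview} outlines the argument and treats the trefoil. In Sections~\ref{sec:assignments} and~\ref{sec:degree}, we define a mod two count of representations and prove Theorem~\ref{thm:extension}. The knots are constructed in Sections~\ref{sec:group} and~\ref{sec:handlebody}, which give the fundamental group of a disk exterior and then the exterior itself. The remaining results are proved in Section~\ref{sec:applications}, and Section~\ref{sec:examples} contains examples.

\section{Background on twisted intersection forms}\label{sec:background}

Homology has integer coefficients unless we say otherwise, and we regard the form on the zero vector space as positive definite. Fix $N$. Let $\g=\mathfrak{u}(N)$, with the invariant inner product $\langle \xi,\eta\rangle=-\tr(\xi\eta)$, and put $d=\dim\g$.

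Let $Z$ be a finite CW complex with one vertex, and let $\rho\colon\pi_1(Z)\to U(N)$. We write $H_*(Z;\rho)$ and $H^*(Z;\rho)$ for homology and cohomology with coefficients in $\g$, on which $\pi_1(Z)$ acts orthogonally through the adjoint representation. Cellular chains and cochains are tuples of elements of $\g$, one for each cell, and we give them the Euclidean norm. The differentials are given by matrices over $\Z[\pi_1(Z)]$ which do not depend on $\rho$.

If $V$ is a compact oriented four-manifold, then $H_2(V;\rho)$ carries a symmetric intersection form $\lambda_V$. For a closed manifold $X$ this form is nondegenerate, and Poincar\'e duality identifies it with the cup product on $H^2(X;\rho)$. Write $b^\pm(X;\rho)$ for its positive and negative indices, and $h^i$ for $\dim H^i$. Then
\begin{equation}\label{eq:index}
h^0(X;\rho)-h^1(X;\rho)+b^+(X;\rho)=d\,\bigl(1-b_1(X)+b^+(X)\bigr).
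\end{equation}
Indeed, the left side is half the sum of the twisted Euler characteristic and the twisted signature, and these equal $d\chi(X)$ and $d\sigma(X)$. For smooth $X$ the signature formula follows from the Atiyah--Singer theorem. It holds for topological $X$ because both signatures are bordism invariants, and smooth and topological bordism over $B\pi_1(X)$ agree rationally; compare \cite[Lemma 5.9]{COT}.

Suppose next that $V$ is a smooth handlebody with handles of index at most two. Push a copy of its spine into general position, so that the two copies meet in finitely many points of their open two-cells. Recording the sign and group element of each point gives a square matrix $M$ over $\Z[\pi_1(V)]$ such that
\begin{equation}\label{eq:matrix}
\lambda_V(c,c)=\langle Mc,c\rangle
\end{equation}
for every $\rho$ and every twisted two-cycle $c$. This construction is effective: from a Kirby diagram one can write the entries of $M$ as integer combinations of words.

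\begin{definition}
A \emph{positive filling} of a homology sphere $Y$ is a compact, connected, oriented topological four-manifold $W$ with $\partial W=Y$, $H_1(W)=0$, and positive definite intersection form. A knot $K\subset Y$ is \emph{$H$-slice} in $W$ if it bounds a locally flat disk which is zero in $H_2(W,Y)$.
\end{definition}

\noindent
Homology balls are the positive fillings with $b_2=0$. A locally flat disk has a normal bundle \cite{FQ}, so it has a compact exterior.

\section{Overview and preliminary notions}\label{sec:overview}

\subsection{Preliminary discussion of the obstruction}

Suppose that $K$ bounds disks in two homology balls $W$ and $W'$, with exteriors $V$ and $E$. A representation of $\pi_1(W)$ is a representation of $\pi_1(V)$ which kills the meridian. If it extends over the closed manifold $X=V\cup -E$, then it gives a representation of $\pi_1(W')$. We will choose $V$ so that Theorem~\ref{thm:extension} supplies this extension for every $E$. Two properties are needed:
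\begin{enumerate}
\item The representations of interest must be joined to the trivial one through representations of $\pi_1(V)$. They are never joined to it through representations of the perfect group $\pi_1(W)$, so the meridian must move away from the identity and then return. This is the role of the knot.
\item The twisted intersection forms of $V$ must be positive definite. We arrange this by adding clasps to the attaching circles of the two-handles, which leaves $\pi_1(V)$ unchanged.
\end{enumerate}

As for Theorem~\ref{thm:extension}, extending a representation over $X$ means solving one equation for each two-cell outside $V$, in one unknown for each one-cell outside $V$. There are generally too many equations for a degree argument. However, near a solution, the error is approximately a cocycle of square zero. It therefore suffices to solve the equations modulo a negative definite subspace. The hypotheses on $V$ allow us to choose this subspace continuously, and of exactly the dimension needed to leave as many equations as unknowns.

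\subsection{The trefoil: an example}

The paths in (1) come from the familiar arc of $SU(2)$-representations of the trefoil group \cite{Klassen}. We record it in a convenient form.

\begin{lemma}\label{lem:trefoil}
There are paths $T_s$ and $S_s$ in $U(2)$, for $s\in[0,1]$, with the following properties. Both start at the identity, $T_sS_sT_s=S_sT_sS_s$, each $T_s$ has the form $\diag(\zeta_s,1)$, and $S_1^2$ is antidiagonal.
\end{lemma}

\begin{proof}
Identify $SU(2)$ with the unit quaternions, so that $\mathbf{i}=\diag(i,-i)$ and $\mathbf{j}$ is antidiagonal. Let
\[
T=\exp(\theta\mathbf{i}),\qquad S=\exp\bigl(\theta(\mathbf{i}\cos\phi+\mathbf{j}\sin\phi)\bigr).
\]
Since $T$ and $S$ have equal traces, the Cayley--Hamilton theorem gives
\[
TST-STS=(\tr(TS)-1)(T-S),
\]
where $\tr(TS)=2\cos^2\theta-2\sin^2\theta\cos\phi$. First increase $\theta$ from $0$ to $\pi/6$ with $\phi=0$. Then increase $\theta$ to $\pi/4$, with $\cos\phi=\cos2\theta/(2\sin^2\theta)$. The relation holds throughout. At the end $\phi=\pi/2$, so $S^2=\mathbf{j}$. Multiplying both matrices by the scalar $e^{i\theta}$ gives the required paths.
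\end{proof}

\section{Assignments and their properties}\label{sec:assignments}

In this section and the next, we assume the hypotheses of Theorem~\ref{thm:extension}. A compact topological manifold has the homotopy type of a finite complex \cite{KS}. Taking a mapping cylinder and collapsing a maximal tree, we replace $(X,V)$ by a finite CW pair with one vertex in which $V$ has dimension at most two. We keep the same notation for this pair.

Let $F$ be the free group on the one-cells of $X$, and let $R_1,R_2,\ldots\in F$ be the attaching words of the two-cells.

\begin{definition}
An \emph{assignment} is a homomorphism $a\colon F\to U(N)$. It is \emph{flat} if $a(R_j)=1$ for all $j$. Its \emph{curvature} is the two-cochain $\Phi(a)$ whose value on the $j$th cell is
\[
\Phi_j(a)=\tfrac12\bigl(a(R_j)-a(R_j)^{-1}\bigr)\in\g.
\]
\end{definition}

\noindent
In a neighborhood of the flat assignments, $\Phi(a)=0$ only if $a$ is flat.

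The coboundary map on two-cochains is given by a matrix over $\Z[\pi_1(X)]$. After choosing a diagonal approximation and a fundamental cycle, so is the cup product pairing on two-cochains. Lift both matrices to $\Z[F]$ and symmetrize the pairing. For each assignment $a$, we obtain a linear map $\delta_a$ from two-cochains to three-cochains and a symmetric bilinear form $Q_a$ on two-cochains. When $a$ is flat, $\delta_a$ is the coboundary map and $Q_a$ induces the cup product on $H^2(X;a)$. All three of $\Phi$, $\delta$, and $Q$ are continuous in $a$ and equivariant under conjugation.

\subsection{Limiting directions of the curvature}

The following lemma uses the comparison between deformations of representations and of connections, as in Goldman--Millson \cite{GM}.

\begin{lemma}\label{lem:isotropy}
Let $a_n$ be assignments with $\Phi(a_n)\neq0$ which converge to a flat assignment $z$. If $\Phi(a_n)/|\Phi(a_n)|$ converges to $c$, then $\delta_zc=0$ and $Q_z(c,c)=0$.
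\end{lemma}

\begin{proof}
The pairs $(a,\Phi(a)/|\Phi(a)|)$ with $\Phi(a)\neq 0$ form a semialgebraic set whose closure contains $(z,c)$. The curve selection lemma \cite[Proposition 8.1.13]{BCR} gives a real analytic arc $a(u)$ with $a(0)=z$ along which the normalized curvature tends to $c$ as $u\to0^+$. Hence there are $k\geq1$ and $\kappa>0$ such that
\[
a(u)(R_j)=1+\kappa u^kc_j+O(u^{k+1})\qquad\text{for all } j.
\]

Let $J_k$ be the Lie group of arcs in $U(N)$ modulo $u^k$. It is the semidirect product of $U(N)$ with a contractible nilpotent group, and its Lie algebra is $\g[u]/(u^k)$. The arc $a(u)$ defines a homomorphism $\alpha\colon\pi_1(X)\to J_k$. The kernel of $J_{k+1}\to J_k$ is a copy of $\g$. Thus, if we lift the values of $\alpha$ on the one-cells to $J_{k+1}$, evaluating the words $R_j$ gives a two-cochain. Changing the lifts changes this cochain by a $z$-twisted coboundary. For the lifts provided by $a(u)$, the cochain is $\kappa c$.

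We compute it again using different lifts. Choose a homotopy equivalence from $X$ to a smooth manifold $\Omega$, such as an open regular neighborhood in a Euclidean space, and make it piecewise smooth on the two-skeleton. The flat $J_k$-bundle over $\Omega$ with holonomy $\alpha$ reduces to $U(N)$, compatibly with its trivialization at the basepoint, because $J_k/U(N)$ is contractible. Its connection therefore has the form
\[
d_z+A,\qquad A=uA_1+\dots+u^{k-1}A_{k-1},
\]
where $d_z$ is a flat unitary connection with holonomy $z$. Now regard $d_z+A$ as a polynomial family of unitary connections. Since it is flat modulo $u^k$, its curvature is
\[
\Theta=u^k\Theta_k+O(u^{k+1}).
\]
The Bianchi identity gives $d_z\Theta_k=0$. The holonomies of this family along the one-cells, taken modulo $u^{k+1}$, are lifts of the values of $\alpha$. Up to an overall sign, the associated two-cochain is obtained by integrating $\Theta_k$ over the two-cells. It follows that $\kappa c$ is a cocycle representing $\pm[\Theta_k]$.

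Finally, the Chern--Simons formula gives
\[
\langle\Theta\wedge\Theta\rangle=d\bigl\langle A\wedge (d_zA+\tfrac13[A\wedge A])\bigr\rangle.
\]
Comparing coefficients of $u^{2k}$ shows that $\langle\Theta_k\wedge\Theta_k\rangle$ is exact. Hence $[c]$ has square zero.
\end{proof}

\subsection{A form of constant negative index}

Let $m$ be the number of one-cells outside $V$, and put
\[
\cA=[0,1]\times U(N)^m.
\]
A point $(s,y)\in\cA$ determines an assignment, given by $\rho_s$ on $V$ and by $y$ on the remaining one-cells. Let $\cZ\subset\cA$ be the compact set of points at which this assignment is flat. Its fiber $\cZ_s$ over $s$ is the set of extensions of $\rho_s$ to $\pi_1(X)$.

Write $C^i$ for the space of relative $i$-cochains of $(X,V)$ with values in $\g$. Then $C^0=0$ and $\dim C^1=dm$. Since each $\rho_s$ is a representation, $\Phi$ maps $\cA$ into $C^2$. Put
\[
\nu=\dim C^2-dm,
\]
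and for $\Lambda>0$ consider the quadratic form
\[
B_a(c)=Q_a(c,c)-\Lambda|\delta_ac|^2,\qquad c\in C^2.
\]

\begin{lemma}\label{lem:constant}
If $\Lambda$ is sufficiently large, then $B_z$ has negative index $\nu$ for every $z\in\cZ$.
\end{lemma}

\begin{proof}
Fix $z\in\cZ$ and use the coefficients it defines. The form on $H_2(V;z)$ is positive definite, so $H_2(V;z)$ injects into $H_2(X;z)$. Dually, $H^2(X;z)\to H^2(V;z)$ is onto. Its kernel, which is the image of $H^2(X,V;z)$, is the orthogonal complement of a positive definite subspace. Consequently the restriction of $Q_z$ to $\ker\delta_z\subset C^2$ has negative index $b^-(X;z)$.

The long exact sequence of the pair may be cut off after $H^2(V;z)$. This gives
\[
h^1(X,V;z)-h^2(X,V;z)=d\chi(V)-h^0(X;z)+h^1(X;z)-h^2(X;z).
\]
Since $C^0=0$, the rank of $\delta_z$ on $C^2$ is $\nu+h^1(X,V;z)-h^2(X,V;z)$. Our hypotheses give $\chi(V)=1-b_1(X)+b^+(X)$. Combining these equalities with \eqref{eq:index}, we obtain
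\begin{equation}\label{eq:nu}
\rank\delta_z+b^-(X;z)=\nu.
\end{equation}

A subspace on which $B_z$ is negative definite meets $\ker\delta_z$ in dimension at most $b^-(X;z)$. By \eqref{eq:nu}, its dimension is at most $\nu$. Conversely, take the sum of a maximal negative definite subspace of $\ker\delta_z$ and a complement of $\ker\delta_z$. This has dimension $\nu$, and $B_z$ is negative definite on it when $\Lambda$ is large. The set of $z\in\cZ$ at which the negative index is at least $\nu$ is open and increases with $\Lambda$. By compactness, one value of $\Lambda$ works on all of $\cZ$.
\end{proof}

\section{A numerical invariant}\label{sec:degree}

Fix $\Lambda$ as in Lemma~\ref{lem:constant}. On $\cZ$, the lowest $\nu$ eigenvalues of $B_a$ are negative and the others are nonnegative. On some open neighborhood $\cU$ of $\cZ$, the lowest $\nu$ eigenvalues thus remain separated from the others. Their eigenspaces span a continuous subbundle $\cN$ of $\cU\times C^2$. The quotient bundle
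\[
\cE=(\cU\times C^2)/\cN
\]
has rank $dm$. Let $\Psi$ be the section of $\cE$ induced by $\Phi$.

\begin{lemma}\label{lem:zeros}
After shrinking $\cU$, the zero set of $\Psi$ is $\cZ$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence $a_n\to z\in\cZ$ with $0\neq\Phi(a_n)\in\cN_{a_n}$. Along a subsequence, the normalized curvatures converge to a unit vector $c\in\cN_z$. Then $B_z(c)<0$, whereas Lemma~\ref{lem:isotropy} gives $B_z(c)=0$.
\end{proof}

Pulling back the mod two Thom class of $\cE$ by $\Psi$ now gives a class in
\[
H^{dm}(\cU,\cU-\cZ;\F_2)\cong H^{dm}(\cA,\cA-\cZ;\F_2).
\]
Let $e$ be its image in $H^{dm}(\cA;\F_2)$.

\begin{definition}
For $s\in[0,1]$, let $n(s)\in\F_2$ be the value of $e$ on the fundamental class of $\cA_s=\{s\}\times U(N)^m$.
\end{definition}

\noindent
The cycles $\cA_s$ are homologous, so $n(s)$ is independent of $s$. By construction, $n(s)=0$ whenever $\cZ_s$ is empty.

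\begin{lemma}\label{lem:one}
We have $n(0)=1$.
\end{lemma}

\begin{proof}
Let $\theta\in\cZ_0$ be the trivial assignment. The derivative of $\Phi|_{\cA_0}$ at $\theta$ is the untwisted coboundary map $C^1\to C^2$, which is injective because $H_1(X,V)=0$. The form $B_\theta$ vanishes on coboundaries, so the image of this map meets $\cN_\theta$ trivially. The composite $C^1\to\cE_\theta$ is therefore an isomorphism. Since $\Phi(\theta)=0$, it is the derivative of $\Psi|_{\cA_0}$ at $\theta$ in any continuous local trivialization of $\cE$. Hence $\theta$ is an isolated zero which contributes $1$ to $n(0)$.

It remains to show that the compact set $\cZ'=\cZ_0-\{\theta\}$ contributes zero. Let $\mathsf{D}\cong(\Z/2)^N$ be the group of diagonal matrices with entries $\pm1$, acting on $\cA_0$ by conjugation. Its fixed points are the tuples of diagonal matrices. A fixed point in $\cZ_0$ is thus an abelian representation which is trivial on $\pi_1(V)$, and so it equals $\theta$. In particular, $\cZ'$ contains no fixed points.

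The bundle $\cE$ and the section $\Psi$ are $\mathsf{D}$-equivariant on an invariant neighborhood of $\cZ'$ in $\cA_0$. Pulling back the equivariant Thom class gives an element of $H^{dm}_{\mathsf{D}}(\cA_0,\cA_0-\cZ';\F_2)$. Its image $e'\in H^{dm}_{\mathsf{D}}(\cA_0;\F_2)$ restricts to zero on the fixed set. By the localization theorem \cite{Hsiang}, the kernel of restriction to the fixed set is a torsion module over the polynomial ring $H^*(B\mathsf{D};\F_2)$. Integration over $\cA_0$ is a module map into this ring, so the integral of $e'$ vanishes. This integral lies in $H^0(B\mathsf{D};\F_2)=\F_2$ and is the contribution of $\cZ'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
By Lemma~\ref{lem:one}, $n(1)=n(0)=1$. Hence $\cZ_1$ is nonempty.
\end{proof}

\section{A group for the disk exterior}\label{sec:group}

Fix a finite presentation of a perfect group,
\[
P=\langle x_1,\dots,x_n\mid r_1,\dots,r_l\rangle,
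\]
and put $b=l-n\geq0$. We can perform row operations on the matrix of exponent sums by multiplying, inverting, and permuting the relators. Since $P$ is perfect, we may therefore assume that the exponent sum of $x_i$ in $r_j$ is $\delta_{ij}$.

\begin{definition}\label{def:G}
Let $G$ be the group with generators $t$, $x_1,\dots,x_n$, and $m_{j,k}$ for $1\leq j\leq l$ and $1\leq k\leq4$, and with relations
\[
m_{j,k}\,t\,m_{j,k}=t\,m_{j,k}\,t \qquad\text{and}\qquad r_j(x)=[v_j,w_j],
\]
where $v_j=m_{j,1}^2m_{j,2}^{-2}$ and $w_j=m_{j,3}^2m_{j,4}^{-2}$.
\end{definition}

\noindent
The abelianization of $G$ is infinite cyclic and generated by $t$. Killing $t$ kills each $m_{j,k}$, so that
\begin{equation}\label{eq:quotient}
G/\langle\!\langle t\rangle\!\rangle\cong P.
\end{equation}

The next proposition joins every unitary representation of $P$, after stabilization, to the trivial representation of $G$. It also applies to approximate representations of $P$.

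\begin{proposition}\label{prop:paths}
Let $X_1,\dots,X_n\in SU(N)$, and let $H_0\subset\C^N$ be a subspace such that each $r_j(X)$ is the identity on $H_0^\perp$. Then the path component of the trivial representation in $\Hom(G,U(3N))$ contains a representation $\rho$ with
\[
\rho(x_i)=\diag(X_i,1,1)\qquad\text{and}\qquad\rank(\rho(t)-1)\leq\dim H_0.
\]
\end{proposition}

\begin{proof}
We write matrices in three blocks of size $N$. With the notation of Lemma~\ref{lem:trefoil}, let $\tau_s=\diag(\zeta_s,1,1)$. Let $S_s'$ act by $S_s$ on the first and second blocks, and let $S_s''$ act by $S_s$ on the first and third blocks. Each is the identity on the remaining block. Both satisfy the braid relation with $\tau_s$. For $A\in SU(N)$, the matrix $D_A=\diag(A,1,1)$ commutes with $\tau_s$.

Consider the real algebraic set
\[
\mathcal{S}=\bigl\{(X,A,B)\in SU(N)^n\times SU(N)^l\times SU(N)^l : r_j(X)=[A_j,B_j]\text{ for all }j\bigr\}.
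\]
To a point of $\mathcal{S}$ we associate the values $t\mapsto\tau_1$, $x_i\mapsto D_{X_i}$, and
\[
m_{j,1}\mapsto D_{A_j}S_1'D_{A_j}^{-1},\quad m_{j,2}\mapsto S_1',\quad
m_{j,3}\mapsto D_{B_j}S_1''D_{B_j}^{-1},\quad m_{j,4}\mapsto S_1''.
\]
The braid relations hold. Since $S_1^2$ is antidiagonal, we have
\[
v_j\mapsto\diag(A_j,A_j^{-1},1)\qquad\text{and}\qquad w_j\mapsto\diag(B_j,1,B_j^{-1}).
\]
The commutator of these matrices is $\diag([A_j,B_j],1,1)$, so the other relations hold as well. We obtain a continuous map $\mathcal{S}\to\Hom(G,U(3N))$.

The commutator map $SU(N)^2\to SU(N)$ is surjective \cite{Goto} and has connected fibers \cite[Theorem 7.2]{AMM}. Hence the projection $\mathcal{S}\to SU(N)^n$ is a closed surjection with connected fibers. Thus $\mathcal{S}$ is connected and, being algebraic, is path connected. The representation associated to $X=A=B=1$ is joined to the trivial one by replacing $\tau_1,S_1',S_1''$ with $\tau_s,S_s',S_s''$. Along this path $v_j$ and $w_j$ remain the identity. The whole image of $\mathcal{S}$ therefore lies in the path component of the trivial representation.

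For the given $X$, each $r_j(X)$ lies in $SU(H_0)$. Choose $A_j$ and $B_j$ in $SU(H_0)$ with $[A_j,B_j]=r_j(X)$, and extend them by the identity. In the associated representation, the images of $t$ and the $m_{j,k}$ preserve $H_0^{\oplus3}$ and its orthogonal complement. On the complement they act by $\tau_1$, $S_1'$, and $S_1''$. Deform these to the identity as above, making no change on $H_0^{\oplus3}$ and no change to the images of the $x_i$. The images of $v_j$ and $w_j$ stay constant, so this is a path of representations of $G$. Its endpoint is the required $\rho$.
\end{proof}

\section{A definite handlebody}\label{sec:handlebody}

We now realize $G$ by a disk exterior whose twisted intersection forms are all positive definite. Let $p=n+4l$. List the generators in Definition~\ref{def:G} as $g_0=t,g_1,\dots,g_p$. List the relators as $R_1,\dots,R_{p+b}$, in such a way that for $i\geq1$ the exponent sum of $g_i$ in $R_j$ is $\delta_{ij}$. For $j>p$, the exponent sum of $t$ in $R_j$ is also zero.

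\subsection{The Kirby diagram}

Draw an unlink of $p+1$ dotted circles, each meeting a ball $D^2\times[0,1]\subset S^3$ in one vertical arc. Let $\Sigma\subset D^2$ be the complement of the corresponding $p+1$ points, and fix a basepoint $*\in\Sigma$. We identify $g_0,\dots,g_p$ with standard simple loops generating $\pi_1(\Sigma,*)$.

Cut the ball into $p+b$ horizontal slabs. In the $j$th slab, choose a knot $L_j^0$ which misses the dotted circles, is based at a point over $*$, and represents $R_j$. By changing crossings of $L_j^0$ with itself, we make it unknotted in $S^3$. Give it framing $0$ if $j\leq p$ and framing $+1$ if $j>p$. This diagram describes a handlebody $V_0$ with fundamental group $G$.

Fix an integer $k\geq0$. In the $j$th slab, reserve $k(p+1)$ thin horizontal layers above $L_j^0$, with $k$ layers for each $i\in\{0,\dots,p\}$. In each layer of type $i$, place an untwisted Whitehead double of the loop $g_i$, with its clasp over $*$. Join $L_j^0$ and these curves in succession by vertical bands near $*$. We attach the first band at the basepoint of $L_j^0$, which we take to be its highest point, and we attach the bands meeting any one Whitehead double to the same hook of its clasp. Call the resulting knot $L_j$, and give it the same framing coefficient as $L_j^0$.

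Each clasp is encircled by a small unknot which links its two strands with opposite signs. We choose the sign of every clasp so that blowing down this unknot with framing $+1$ undoes the clasp. Let $V$ be the handlebody with two-handles attached along the $L_j$. Observe that:
\begin{enumerate}
\item $L_j$ represents $R_j$, so $\pi_1(V)=G$.
\item $L_j$ is a connected sum of unknots, so it is an unknot in its slab.
\item Undoing all the clasps recovers the diagram of $V_0$ up to isotopy.
\end{enumerate}

\begin{proposition}\label{prop:definite}
There is a value of $k$, computable from the presentation, such that the intersection form on $H_2(V;\rho)$ is positive definite for all $N$ and all $\rho\colon G\to U(N)$.
\end{proposition}

\begin{proof}
The handlebodies $V$ and $V_0$ have the same twisted chain complex. For a two-chain $c=(c_j)\in\g^{p+b}$, define $\Delta(c)\geq 0$ by
\[
\Delta(c)^2=\sum_{i,j}|(1-g_i)c_j|^2.
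\]
Attach a $(+1)$-framed two-handle to $V$ along each of the small unknots. By (3), the result is the connected sum of $V_0$ with one copy of $\mathbb{CP}^2$ for each clasp. To undo a clasp of type $i$ on $L_j$, one slides its two strands over the new handle with opposite signs. Relative to the basepoint of $L_j$, these strands carry the group elements $1$ and $g_i^{\pm1}$. Hence a twisted cycle $c$ of $V$ maps to the same cycle of $V_0$, plus $\pm(1-g_i^{\pm1})c_j$ times the exceptional sphere of each such clasp. It follows that
\begin{equation}\label{eq:clasps}
\lambda_V(c,c)=\lambda_{V_0}(c,c)+k\Delta(c)^2.
\end{equation}

We now bound the first term from below. If $\gamma\in G$ is a word of length $\ell$, then $|(\gamma-1)c_j|\leq\ell\Delta(c)$, since $G$ acts orthogonally. Thus, for any matrix $A$ over $\Z[G]$ with augmentation $\bar A$, we have
\begin{equation}\label{eq:augmentation}
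|Ac-\bar Ac|\leq C_A\,\Delta(c),
\end{equation}
where $C_A$ is computable from the words in $A$ and does not depend on $N$ or $\rho$.

Let $c$ be a cycle. Write $c=(c',c'')$, where $c'$ consists of the first $p$ coordinates. By our choice of exponent sums, $c'$ is the part of the untwisted boundary of $c$ on the one-cells $g_1,\dots,g_p$. Applying \eqref{eq:augmentation} to the boundary matrix gives $|c'|\leq C_1\Delta(c)$.

Let $M$ be the matrix of \eqref{eq:matrix} for $V_0$. The last $b$ handles are ordinary cycles, attached along a $(+1)$-framed unlink, so the corresponding block of $\bar M$ is the identity. Therefore $\langle\bar Mc,c\rangle\geq|c|^2-C_2|c|\,|c'|$. Applying \eqref{eq:augmentation} to $M$ now gives
\[
\lambda_{V_0}(c,c)\geq|c|^2-C_3|c|\,\Delta(c).
\]
The constants $C_1$, $C_2$, and $C_3$ are computable and do not depend on $k$, $N$, or $\rho$. If $k>C_3^2/4$, then \eqref{eq:clasps} is positive for every nonzero cycle $c$.
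\end{proof}

\subsection{The knot}

Fix $k$ as in Proposition~\ref{prop:definite}. Let $W$ be the handlebody obtained by omitting the dotted circle $t$ from the diagram of $V$. That circle becomes a knot $K$ in $Y=\partial W$. It bounds a smooth disk $D\subset W$ with exterior $V$ and meridian $t$.

\begin{lemma}\label{lem:knot}
The manifold $Y$ is a homology sphere, and $W$ is a smooth positive filling with $\pi_1(W)=P$ and $b_2(W)=b$. The disk $D$ is null-homologous, and the inclusion induces a surjection $q\colon\pi_1(Y)\to P$. If $b=0$, then $Y$ also bounds a smooth contractible manifold.
\end{lemma}

\begin{proof}
We have $\pi_1(W)=P$ by \eqref{eq:quotient}, so $H_1(W)=0$. The last $b$ handles form a basis for both $H_2(V)$ and $H_2(W)$, and in this basis the intersection form is the identity. Hence $Y$ is a homology sphere. Every class in $H_2(W)$ is represented in $V$, and so has intersection number zero with $D$. Thus $D$ is null-homologous. The map $q$ is onto because $W$ has no three-handles.

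Suppose $b=0$. The $L_j$ then form a zero-framed unlink, so we may exchange the dots and zeros in the diagram of $W$. This gives a handlebody $W^*$ with boundary $Y$. The group of the unlink $\bigcup L_j$ is the free product of infinite cyclic groups $\langle y_j\rangle$, one for each slab. The former dotted circle $g_i$ crosses each slab once, and its linking number with $L_j$ is $\pm\delta_{ij}$. It therefore represents $y_i^{\pm1}$. Hence $W^*$ is a simply connected two-handlebody of Euler characteristic one, and so it is contractible.
\end{proof}

\section{Applications}\label{sec:applications}

We use soficity through the following immediate consequence of its definition; see \cite{ES06}. Suppose a word $w$ in the $x_i$ is nontrivial in a sofic quotient of $P$. Then for every $\varepsilon>0$ there are $N\geq1$ and permutations $X_1,\dots,X_n$ of an $N$-element set such that each $r_j(X)$ moves at most $\varepsilon N$ points, while $w(X)$ moves at least $N/2$ points. By passing to two copies of the set, we may take the permutations to be even.

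\begin{theorem}\label{thm:general}
Let $(Y,K)$ be constructed as above from a finite presentation of a perfect group $P$. Suppose that $K$ is $H$-slice in a positive filling $W'$. If $\gamma\in\pi_1(Y)$ is trivial in $\pi_1(W')$, then $q(\gamma)$ is trivial in every sofic quotient of $P$.
\end{theorem}

\begin{proof}
Let $E$ be the exterior of a null-homologous disk for $K$ in $W'$, and put $b'=b_2(W')$. The exact sequence of $(W',E)$ shows that $H_1(E)\cong\Z$, generated by a meridian, and that $H_2(E)\to H_2(W')$ is an isomorphism. Both disks induce the Seifert framing on $K$, so $\partial V$ and $\partial E$ are both the zero-surgery on $K$. Form the closed manifold
\[
\widehat X=V\cup -E.
\]
The map $H_1(V)\to H_1(\widehat X)$ is an isomorphism of infinite cyclic groups. Hence $b_2(\widehat X)=\chi(\widehat X)=b+b'$. Novikov additivity gives $\sigma(\widehat X)=b-b'$, so that $b^+(\widehat X)=b=b_2(V)$. By Theorem~\ref{thm:extension} and Proposition~\ref{prop:definite}, every unitary representation of $G$ in the path component of the trivial representation extends to $\pi_1(\widehat X)$.

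Represent $\gamma$ by a loop in the exterior of $K$, and let $w$ be a word in the $x_i$ representing $q(\gamma)$. In $\pi_1(E)$, this loop lies in the normal closure of the meridian. In $G$, it agrees with $w$ modulo the normal closure of $t$. Therefore, in $\pi_1(\widehat X)$, the element $w$ is a product of some number $C$ of conjugates of $t^{\pm1}$. The function $A\mapsto\rank(A-1)$ is subadditive on products and invariant under conjugation and inversion. Every representation $\rho$ of $\pi_1(\widehat X)$ thus satisfies
\begin{equation}\label{eq:rank}
\rank(\rho(w)-1)\leq C\rank(\rho(t)-1).
\end{equation}

Suppose that $w$ is nontrivial in a sofic quotient of $P$. Given $\varepsilon>0$, choose even permutations $X_i$ as above and regard them as elements of $SU(N)$. Let $H_0$ be spanned by the basis vectors moved by some $r_j(X)$, so that $\dim H_0\leq l\varepsilon N$. Let $\rho$ be the representation given by Proposition~\ref{prop:paths}, and extend it to $\pi_1(\widehat X)$. A permutation matrix which moves $a$ basis vectors differs from the identity by a matrix of rank at least $a/2$. Hence \eqref{eq:rank} gives
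\[
N/4\leq Cl\varepsilon N.
\]
This is false when $\varepsilon$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply the construction to a balanced presentation of $P$. Then $b=0$, and parts (1) and (2) follow from Lemma~\ref{lem:knot}. For (3), let $W'$ carry a concordance from $(Y,K)$ to $(Y',K')$. Then
\[
W'\cup_{Y'}-W'\cup_YW
\]
is a homology ball with boundary $Y$. The concordance, its reverse, and $D$ together form a locally flat disk in it with boundary $K$. A loop in $Y$ which is null-homotopic in $W'$ is null-homotopic in this ball. Since $P$ is sofic, Theorem~\ref{thm:general} shows that such a loop lies in the kernel of $q$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:zeeman}]
Take $P\neq1$ in Theorem~\ref{thm:main}. If $K$ bounds a locally flat disk in a contractible manifold, delete a small ball centered on the disk. If it bounds a PL disk, delete a regular neighborhood of an arc in the disk through its cone points. In either case, we obtain a locally flat concordance from $K$ to a knot in $S^3$ inside a simply connected homology cobordism. This contradicts part (3).
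\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:everyclass}]
Let $(Z,J)$ represent the given class, and let $(Y,K)$ be as in Theorem~\ref{thm:main}. By part (2), $(Y,K)\#(Z,J)$ represents the same class. Suppose $W'$ carries a concordance from this sum. Take its connected sum, along an arc in the annulus, with the product concordance of $-(Z,J)$. Precede the result with the standard concordance from $(Y,K)$ to $(Y,K)\#(Z,J)\#-(Z,J)$. A loop in $Y$ which dies in $W'$ also dies in this composite. By part (3), the image of $\pi_1(Y)$ in $\pi_1(W')$ surjects onto $P$.
\end{proof}

For Theorem~\ref{thm:undecidable}, we need a form of the Adian--Rabin construction \cite{Rabin} which stays within the class of sofic groups. This class is closed under direct products and free products \cite{ES06}, and under amalgamation over amenable subgroups \cite{ES11, Paunescu}.

\begin{lemma}\label{lem:rabin}
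There is a computable family of finite presentations of perfect sofic groups, with fixed numbers of generators and relators, for which no algorithm decides triviality.
\end{lemma}

\begin{proof}
Kharlampovich \cite{Kharlampovich} constructed a finitely presented solvable group $\Gamma$ with unsolvable word problem. Let $\gamma_1,\dots,\gamma_h$ generate $\Gamma$. The group $\Pi=\Gamma*\langle z\rangle$ is generated by the elements $a_0=z$ and $a_i=\gamma_iz$, all of which have infinite order. Given a word $w$ in the $\gamma_i$, put $\omega=[w,z]$. This element is trivial if $w=1$ in $\Gamma$, and has infinite order otherwise.

Let $\Pi'$ be a second copy of $\Pi$, with elements $a_i'$ and $\omega'$. For $0\leq i\leq h$, take trefoil groups $T_i$ and $T_i'$, with meridian-longitude pairs $(\mu_i,\lambda_i)$ and $(\mu_i',\lambda_i')$. Define $P_w$ to be the free product of $\Pi\times\Pi'$ with these groups, modulo the relations
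\[
\mu_i=\omega',\qquad\lambda_i=a_i,\qquad\mu_i'=\omega,\qquad\lambda_i'=a_i'.
\]
The numbers of generators and relators do not depend on $w$. The longitudes and the elements $\omega$ and $\omega'$ are null-homologous, so $P_w$ is perfect.

If $w=1$, then the meridians are trivial. This kills the trefoil groups, and hence all the $a_i$ and $a_i'$. Thus $P_w=1$. If $w\neq1$, then $P_w$ is obtained from $\Pi\times\Pi'$ by successively amalgamating trefoil groups over subgroups isomorphic to $\Z^2$. It is therefore nontrivial. It is sofic because $\Gamma$ is amenable and the trefoil group is residually finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undecidable}]
Apply the construction of Sections~\ref{sec:group} and~\ref{sec:handlebody} to the presentations $P_w$. Every step is effective, including the choice of $k$ in Proposition~\ref{prop:definite}. We obtain computable surgery diagrams for knots $(Y_w,K_w)$, with $b$ independent of $w$.

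If $P_w=1$, then by Lemma~\ref{lem:knot}, $K_w$ bounds a smooth null-homologous disk in a smooth, simply connected positive filling with $b_2=b$. If $P_w\neq1$, then by Theorem~\ref{thm:general}, $K_w$ is not $H$-slice in any simply connected topological positive filling. An algorithm for any of the problems in the statement would therefore decide whether $P_w$ is trivial.
\end{proof}

\section{Examples}\label{sec:examples}

The fundamental group of a homology three-sphere is perfect, has a balanced presentation coming from a Heegaard splitting, and is residually finite by \cite{Hempel} and geometrization. Theorem~\ref{thm:main} thus applies to all of these groups.

\begin{example}
Let $P$ be the binary icosahedral group, presented as
\[
\langle x_1,x_2\mid x_1^3=(x_1x_2)^2,\ x_2^5=(x_1x_2)^2\rangle.
\]
Here $n=l=2$, so $W$ has ten one-handles and ten two-handles. Every homology ball in which $K$ is slice has a fundamental group of order at least $120$, and $W$ attains this bound. Exchanging the dots and zeros in the diagram of $W$ gives a contractible manifold with the same boundary.
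\end{example}

\begin{example}
Let $P=\pi_1(\Sigma(2,3,7))$, which contains a free group of rank two. A free subgroup lifts along any surjection. Hence the resulting knot is smoothly slice in a homology ball, but the fundamental group of every topological homology ball in which it is slice contains a free group of rank two.
\end{example}

\end{document}
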